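# NEGATIVE REFRACTIVE INDEX AND A PERFECT LENS IN A LOSSLESS HIGH-CONTRAST COMPOSITE

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider $\varepsilon$-periodic composites of two positive, lossless, non-dispersive materials in the double-porosity scaling, in any dimension $d\ge2$. We show that, in frequency windows of width $\varepsilon^2$, such a composite can homogenize to a medium whose stiffness and density are both negative. For one fixed period cell, this holds at real frequencies for samples of arbitrary smooth shape, with error $O(\varepsilon)$ in the operator norm. For a second cell, made of round inclusions, a slab of thickness $L$ converges to Pendry's perfect lens. It restores evanescent waves with tangential wavenumbers up to $(1-\eta)L^{-1}\log(1/\varepsilon)$, for every $\eta\in(0,1)$.

## 1. Introduction

A medium whose two constitutive coefficients are both negative has a negative refractive index [23]. Pendry [19] observed that a slab in which both equal $-1$ amplifies evanescent waves, and so forms images with unlimited resolution. A central motive for studying resonant composites is the hope of obtaining such media from ordinary materials by homogenization. We prove that this is possible for scalar waves, without using absorption or a negative constituent.

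### Problem outline

Let $A_\varepsilon=-\operatorname{div}(a_\varepsilon\nabla\cdot)$ on $L^2(\mathbb R^d)$, where $a_\varepsilon=\varepsilon^2$ in a "soft" material and $a_\varepsilon=1$ in a "stiff" one. The soft material forms an $\varepsilon$-periodic array of inclusions in a region $\Omega$. Some inclusions have a stiff core, as in the stiff-soft-stiff composite of Lim [15]. Following that paper, we call the connected stiff component the *landscape*.

We study $(A_\varepsilon-z)u=f$ at
$$z=\lambda-\varepsilon^2\mu, \tag{1.1}$$
where $\lambda$ is a Dirichlet eigenvalue of an inclusion, with eigenfunctions of zero mean. The limit equation in $\Omega$ will be
$$-a(\mu)\Delta u-\lambda\rho\,u=f,\qquad a(\mu)=a_0\,\frac{\mu-\mu_L}{\mu-\mu_T},\qquad a_0>0,\quad 0<\mu_T<\mu_L. \tag{1.2}$$
The stiffness $a(\mu)$ is negative for $\mu_T<\mu<\mu_L$. The density $\rho$ is made negative by choosing the size of the annular inclusions.

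The difficulty is stability. For real $\mu$ the problem has no coercivity that is uniform in $\varepsilon$. Waves of wavelength comparable to $\varepsilon$ may exist in the bulk or along $\partial\Omega$, and (1.2) does not describe them. The proof has three ingredients:

- **(A)** Dirichlet-to-Neumann maps of the inclusions, which reduce the problem to a bounded but indefinite form on the landscape.
- **(B)** Test functions that reverse the sign of the macroscopic part of a field and keep its microscopic part. They exclude the short waves.
- **(C)** A two-scale expansion and a duality argument, which give the rate.

### Existing literature

The frequency-dependent density of double-porosity composites was found by Zhikov [24]; see also Bouchitté and Felbacq [5]. Operator-norm estimates were proved by Cherednichenko and Cooper [8] and improved to $O(\varepsilon^2)$ by Cherednichenko, Ershova and Kiselev [9], who emphasize the link with metamaterials. Lim [15] extended them to annular inclusions. Recent work treats random media [2] and anisotropic fibres [10]. In this theory the macroscopic stiffness is never negative. The estimates of [9, 15] keep $z$ at a fixed distance from the real axis, so they do not resolve the window (1.1).

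The idea of combining monopole and dipole resonances comes from physics [12, 14]. The closest mathematical results known to us are the following. Chen and Lipton [7] construct double-negative Bloch waves using a dispersive phase of negative permittivity. Lamacz and Schweizer [13] derive a negative index for Maxwell's equations from absorbing resonators and thin metallic wires. Ammari, Fitzpatrick, Lee, Yu and Zhang [1] derive double negativity for dilute clouds of bubble dimers through a point-interaction approximation. Homogenization with inclusions that are themselves negative is studied in [4, 6], and [4] identifies the bulk and boundary resonances that obstruct it. Proofs of superlensing such as [18] take the negative medium as given. To our knowledge, neither a double-negative body nor a perfect lens has previously been obtained as a homogenization limit of positive lossless phases with a fixed period cell.

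Ingredient (A) is in the spirit of [9, 15]. Ingredient (B) is a two-scale version of T-coercivity [3]. Ingredient (C) follows [20, 22, 25]. A logarithmic resolution law for imperfect lenses was predicted in [16, 21].

### Motivation for the two period cells

*Model B* consists of balls. It suffices for a slab, where the tangential quasimomentum is conserved and reflection symmetry excludes short waves. A curved boundary mixes all quasimomenta. For that case we use *Model P*, in which thin soft plates almost cut the landscape into cubes. Near resonance, each plate acts as a negative conductance between two neighbouring cubes.

### Main results

- **A lossless double-negative body** (Theorem 7.1(a)). For Model P and real $\mu$ in an interval independent of $\Omega$, the outgoing resolvent converges to that of the double-negative medium (1.2), with operator-norm error $O(\varepsilon)$.
- **Arbitrary absorbing media** (Theorem 7.1(b)). For non-real $\mu$, every pair $(a,\rho)$ with $\operatorname{Im}a<0$ and $\rho\in\mathbb R\setminus\{1\}$ arises in the same sense.
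- **A lossless perfect lens** (Theorem 8.1 and Corollary 8.2). A slab of Model B reproduces an object on an image plane, over a band of wavenumbers that exhausts almost all of $\mathbb R^{d-1}$ as $\varepsilon\to0$.

### Structure of paper

Section 2 fixes notation, and Section 3 defines the composites. Section 4 identifies $\rho$ and $a(\mu)$. Section 5 proves the error estimate under a stability condition, which is verified in Section 6. Sections 7 and 8 contain the main results.

## 2. Preliminaries

We write $Q=(-\frac12,\frac12)^d$, $x=(x',x_d)$, $\langle\xi\rangle=1+|\xi|$, and $v^\varepsilon(y)=v(\varepsilon y)$. Forms are linear in the first argument. The norms of $L^2(U)$ and $H^1(U)$, for the domain $U$ of Section 3.2, are $\|\cdot\|$ and $\|\cdot\|_1$. The norm of $L^2(S\cap U)$ is $\|\cdot\|_S$. Constants $C,c>0$ do not depend on $\varepsilon$, which is always assumed small.

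Let $U$ be a ball, and let $\tilde v$ be the outgoing solution of $(\Delta+z)\tilde v=0$ outside $U$ with the same trace as $v$. Set
$$\mathfrak d_z(v,w)=-\int_{\partial U}\partial_r\tilde v\,\bar w. \tag{2.1}$$
This form is bounded on $H^1(U)$ and analytic in $z$ near any $\lambda>0$. It satisfies
$$\operatorname{Re}\mathfrak d_\lambda(v,v)\ge0\ge\operatorname{Im}\mathfrak d_\lambda(v,v). \tag{2.2}$$
These standard facts follow by separation of variables; see, for instance, [17].

## 3. Problem formulation

### 3.1 The period cells

An *annular inclusion* of radius $r$ is a ball with a concentric stiff core of radius $r/2$ and a soft outer shell. All other inclusions are entirely soft.

**Definition 3.1 (Model B).** The inclusions are the $\mathbb Z^d$-translates of a soft ball of radius $R$ centred at $0$, and of $2d$ annular inclusions of radius $r$ centred at $\pm e_j/4$. The number $\lambda$ is the second Dirichlet eigenvalue of the soft ball. Its eigenspace has an orthonormal basis of the form $\phi_j=y_jf(|y|)$, $1\le j\le d$.

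**Definition 3.2 (Model P).** The inclusions are the $\mathbb Z^d$-translates of an annular inclusion of radius $r$ centred at $0$, and of the soft plates
$$D_j=\{|y_j-\tfrac12|<b,\ \ |y_i|<\tfrac12-2b\ \text{ for } i\ne j\},\qquad 1\le j\le d.$$
We let $\phi_j$ be the normalized multiple of
$$\sin\frac{\pi(y_j-\frac12)}b\ \prod_{i\ne j}\cos\frac{\pi y_i}{1-4b},$$
and $\lambda$ its Dirichlet eigenvalue in $D_j$. We take $b$ transcendental, so that this eigenvalue is simple.

For an inclusion $D$, consider the form $\int_D|\nabla v|^2$ on those $v\in H^1_0(D)$ that are constant on the core, if there is one. Let $T_D$ be the associated operator in the $L^2(D)$-closure of this space. Let $s_1<s_2$ be the first two radial eigenvalues for the annular inclusion of radius $1$. In both models we require
$$s:=\lambda r^2\in(s_1,s_2),\qquad s\text{ is not an eigenvalue for that inclusion}. \tag{3.1}$$

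Thus $r=O(R)$ or $r=O(b)$. For small $R$ or $b$, the inclusions have disjoint closures and the landscape $F$ outside them is connected. In Model B no inclusion meets $\partial Q$. Both models are invariant under permutations and reflections of the coordinates.

If $D$ is the inclusion carrying $\phi_j$, put
$$\ell_j(v)=\int_{\partial D}v\,\partial_\nu\phi_j=\int_D(\nabla v\cdot\nabla\phi_j-\lambda v\phi_j),\qquad \ell_{j,n}(v)=\ell_j(v(\cdot+n)).$$
Since $\phi_j$ has zero mean, $\ell_j(1)=0$.

### 3.2 The samples

**Body.** Let $\Omega$ be a bounded smooth domain with connected exterior, and let $Z=\{n\in\mathbb Z^d:\varepsilon n\in\Omega\}$. We retain the inclusions $\varepsilon D$ for which $D$ meets a cell $Q+n$ with $n\in Z$. Let $U$ be a ball containing $\overline\Omega$, and let $\mathfrak d_z$ be the form (2.1).

**Slab.** Let $\Omega=\{0<x_d<L\}$ with $L$ fixed and $L/\varepsilon\in\mathbb N$. After translating the lattice, we fill $\Omega$ with whole cells of Model B. We work with quasiperiodic functions
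$$v=\sum_{k\in\mathbb Z^{d-1}}\hat v_k(x_d)\,e^{i(\xi+2\pi k/\varepsilon)\cdot x'},\qquad |\xi|\le L^{-1}\log(1/\varepsilon), \tag{3.2}$$
and call the $k$-th term the component of *order* $k$. Here $U$ is one period of $\Omega$, integrals over $U$ are divided by $\varepsilon^{d-1}$, and $H^1(U)$ consists of functions (3.2). Write $\mathbf v=(\hat v_0(0),\hat v_0(L))$ and
$$\mathfrak d_z(v,w)=-i\,\mathbf v\cdot\bar{\mathbf w}+\sum_{x_d\in\{0,L\}}\sum_{k\ne0}\big(|\xi+2\pi k/\varepsilon|^2-z\big)^{1/2}\,\hat v_k\overline{\hat w_k}. \tag{3.3}$$
This imposes the exact radiation condition on the non-zero orders. Order zero carries an auxiliary impedance condition, which is removed in Section 8.

*For the slab, $\mu$ is real, and the constants in Sections 5 and 6 may grow like a fixed power of $\langle\xi\rangle$.* By (3.2), this is at most a power of $\log(1/\varepsilon)$.

In both cases, $F_\varepsilon$ is the complement of the retained inclusions. The coefficient $a_\varepsilon$ equals $\varepsilon^2$ on their soft parts and $1$ elsewhere.

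## 4. Identifying the homogenized coefficients

### 4.1 The density

Define
$$\rho=1+\lambda\sum_{D}\sum_{\nu\neq\lambda}\frac{\big(\int_D\varphi\big)^2}{\nu-\lambda}. \tag{4.1}$$
Here $D$ runs over the inclusions of one period, and $(\nu,\varphi)$ over real orthonormal eigenpairs of $T_D$. Thus $\lambda\rho$ is the value of Zhikov's function at $\lambda$.

**Lemma 4.1.** *In Model B, any prescribed $\rho\in\mathbb R\setminus\{1\}$ is attained for suitable $R$ and $r$. In Model P, for each small $b$, all but finitely many real values are attained by varying $r$.*

*Proof.* For an annular inclusion, eigenfunctions of non-zero angular order have zero mean. A radial eigenfunction satisfies $\nu\int_D\varphi=-\int_{\partial D}\partial_r\varphi\ne0$. By scaling, the annular inclusions therefore contribute $\lambda^{-d/2}k(s)$ to (4.1), where $k$ is a fixed continuous function running from $-\infty$ to $+\infty$ on $(s_1,s_2)$. Condition (3.1) removes finitely many $s$. This proves the claim for Model P.

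In Model B, scaling gives $(\rho-1)\lambda^{d/2}=k(s)+\text{const}$. For fixed $\rho\ne1$ and small $R$, the left side avoids the finitely many excluded values. ∎

### 4.2 The stiffness

Let $\mathcal V$ consist of the sums of a linear function and a periodic $H^1$ function on $F$, modulo constants. Let $\mathcal V_0$ be the subspace of periodic functions. On $\mathcal V$ put
$$(v,w)_F=\int_{F\cap Q}\nabla v\cdot\nabla\bar w,\qquad \mathfrak q(v,w)=(v,w)_F-\frac1\mu\sum_{j=1}^d\ell_j(v)\overline{\ell_j(w)}. \tag{4.2}$$
Let $h_j\in y_j+\mathcal V_0$ be orthogonal to $\mathcal V_0$, and let $\theta_j\in\mathcal V_0$ represent $\ell_j$ on $\mathcal V_0$. Both are real, and we choose the representatives that are odd in $y_j$ and even in the other variables. By symmetry,
$$(h_i,h_j)_F=a_0\delta_{ij},\qquad(\theta_i,\theta_j)_F=\mu_T\delta_{ij},\qquad \ell_i(h_j)=p\,\delta_{ij},$$
with $a_0,\mu_T>0$. Set $\mu_L=\mu_T+p^2/a_0$. On $\mathcal V$, the functional $\ell_j$ is represented by $\theta_j+(p/a_0)h_j$. Hence
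$$\mu_T=\max_{v\in\mathcal V_0}\frac{|\ell_j(v)|^2}{(v,v)_F},\qquad \mu_L=\max_{v\in\mathcal V}\frac{|\ell_j(v)|^2}{(v,v)_F}. \tag{4.3}$$

For $\mu\notin\{0,\mu_T\}$, define
$$\psi_j=h_j+\frac p{\mu-\mu_T}\,\theta_j,\qquad a=a(\mu)=a_0-\frac{p^2}{\mu-\mu_T}.$$
This is the function in (1.2). Substitution in (4.2) gives
$$\mathfrak q(\psi_j,w)=0\quad(w\in\mathcal V_0),\qquad \mathfrak q(\psi_j,y_i)=a\,\delta_{ij}. \tag{4.4}$$

**Lemma 4.2.** *In Model B, $p\neq0$.*

*Proof.* The function $h_j$ is harmonic in $F$, with zero Neumann data. Since $h_j-y_j$ is odd and periodic in $y_j$, it vanishes on the planes $y_j=0$ and $y_j=\pm\frac12$. The maximum principle then gives $y_jh_j\ge0$ in $F\cap Q$.

Now $p$ is a non-zero multiple of $\int_{|y|=R}y_jh_j$. If $p=0$, then $h_j$ has zero Cauchy data on this sphere and vanishes identically, which is false. ∎

For Model P with small $b$, the fact that $p\ne0$ is part of Proposition 6.3.

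## 5. Norm-resolvent asymptotics

Throughout this section $z$ is given by (1.1), with $\operatorname{Im}\mu\le0$ and $\mu\notin\{0,\mu_T,\mu_L\}$. For a body we also assume $a(\mu)\ne-1$. The functions $\hat a,\hat\rho$ equal $a,\rho$ in $\Omega$ and $1$ outside. We write $\Sigma$ for the set of points within $10d\varepsilon$ of $\partial\Omega$. The trace inequality on surfaces parallel to $\partial\Omega$ gives
$$\|v\|_\Sigma\le C\sqrt\varepsilon\,\|v\|_1. \tag{5.1}$$
The same bound holds on each side of $\partial\Omega$ separately, and for any layer of width $O(\varepsilon)$.

### 5.1 Eliminating the inclusions

For an inclusion $D$, let
$$\mathfrak t_z(v,w)=\int_{D\setminus\text{core}}\nabla v\cdot\nabla\bar w+\varepsilon^{-2}\int_{\text{core}}\nabla v\cdot\nabla\bar w-z\int_Dv\bar w.$$
Its Dirichlet-to-Neumann form is $M_D(v,w)=\mathfrak t_z(\tilde v,w)$, where $\tilde v-v\in H^1_0(D)$ and $\mathfrak t_z(\tilde v,\cdot)=0$ on $H_0^1(D)$. For sources in the landscape, the problem for $A_\varepsilon-z$ is equivalent to the one with form
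$$\mathfrak b_\varepsilon(v,w)=\int_{F_\varepsilon\cap U}(\nabla v\cdot\nabla\bar w-zv\bar w)+\varepsilon^d\sum_DM_D(v^\varepsilon,w^\varepsilon)+\mathfrak d_z(v,w).$$
We regard $\mathfrak b_\varepsilon$ as a form on $H^1(U)$ that depends only on restrictions to $F_\varepsilon$. Its principal part is
$$\mathfrak q_\varepsilon(v,w)=\int_{F_\varepsilon\cap U}\nabla v\cdot\nabla\bar w-\frac{\varepsilon^{d-2}}\mu\sum_{j,n}\ell_{j,n}(v^\varepsilon)\overline{\ell_{j,n}(w^\varepsilon)}.$$
The sums run over the retained inclusions in $U$. For the slab they are divided by $\varepsilon^{d-1}$, like the integrals.

**Lemma 5.1.** *The forms $M_D$ are well defined, and*
$$\mathfrak b_\varepsilon(v,w)=\mathfrak q_\varepsilon(v,w)-\lambda\int_U\hat\rho\,v\bar w+\mathfrak d_z(v,w)+O(\varepsilon)\|v\|_1\|w\|_1. \tag{5.2}$$

*Proof.* For a soft inclusion, $z\notin\sigma(T_D)$, and expansion in eigenfunctions gives
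$$M_D(v,w)=\mathfrak t_z(v,w)-\sum_{(\nu,\varphi)}\frac{\mathfrak t_z(v,\varphi)\,\mathfrak t_z(\varphi,w)}{\nu-z}. \tag{5.3}$$
The polar part at $\lambda$ is $-(\lambda-z)^{-1}\sum_j\ell_j(v)\overline{\ell_j(w)}$, summed over the modes $\phi_j$ carried by $D$. It produces the second term of $\mathfrak q_\varepsilon$. The remainder $N_D$ is a bounded form on $H^1(D)$, analytic near $\lambda$.

For an annular inclusion, write the operator of $\mathfrak t_z$ on $H^1_0(D)$ as $S_z+\varepsilon^{-2}K$, where $K\geq0$ represents the integral over the core. The kernel $H_0$ of $K$ consists of the functions constant on the core. By Poincaré's inequality and extension from the core, $K$ is bounded below on $H_0^\perp$. The compression of $S_\lambda$ to $H_0$ is invertible by (3.1). Taking a Schur complement shows that $(S_z+\varepsilon^{-2}K)^{-1}$ equals the inverse of this compression, extended by zero, up to $O(\varepsilon^2)$. Now lift the boundary data by functions vanishing on the core. We find that $N_D:=M_D$ is within $O(\varepsilon^2)$ of the form for a rigid core at $z=\lambda$. On constants, the latter is again given by (5.3).

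Thus all $N_D$ are uniformly bounded. Taking $v=w=1$ and summing over one period gives
$$z|F\cap Q|-\sum_DN_D(1,1)=\lambda\rho+O(\varepsilon^2).$$
In each period inside $\Omega\setminus\Sigma$, replace $v$ and $w$ by their means in the terms involving $N_D$ and $v\bar w$. By Poincaré's inequality the total error is $O(\varepsilon)\|v\|_1\|w\|_1$. By (5.1), the periods meeting $\Sigma$ contribute an error of the same size. Outside the sample we use $z-\lambda=O(\varepsilon^2)$. ∎

Let $Ev$ be obtained by replacing $v$, in each retained inclusion, by the harmonic function with the same trace. Each inclusion has a connected collar in the landscape. Extension from these collars and scaling give
$$\|\nabla Ev\|\le C\|\nabla v\|_{F_\varepsilon},\qquad\|Ev\|_1\le C\|v\|_1. \tag{5.4}$$

### 5.2 The homogenized problem

Put $z_0=\lambda$ for a body and $z_0=z$ for the slab, and define
$$\mathfrak b_0(v,w)=\int_U(\hat a\nabla v\cdot\nabla\bar w-z_0\hat\rho\,v\bar w)+\mathfrak d_{z_0}(v,w).$$
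For $u\in H^1(U)$, let $\|u\|_*$ be the sum of its $H^2$ norms on $U\cap\Omega$ and $U\setminus\overline\Omega$.

**Lemma 5.2.** *For a body, let $\mathcal F(w)=\int f\bar w$ with $f\in L^2(U)$. For the slab, let $\mathcal F(w)=\int f\bar w+g\cdot\bar{\mathbf w}$, with $f\in L^2(U)$ of order zero and $g\in\mathbb C^2$. Then $\mathfrak b_0(u_0,\cdot)=\mathcal F$ has a unique piecewise $H^2$ solution, required to be of order zero for the slab. It satisfies $\|u_0\|_*\le C(\|f\|+|g|)$. The same holds for the adjoint problem.*

*Proof.* For a body, the Lopatinskii determinant of the transmission conditions is a non-zero multiple of $1+a$ (compare [11]). The problem is therefore Fredholm in piecewise $H^2$ for all $a$ in the connected set $\mathbb C\setminus\{0,-1\}$. Its index is zero, as for $a=1$.

Since $\operatorname{Im}a(\mu)\le0$, a solution of the homogeneous problem has $\operatorname{Im}\mathfrak d_\lambda(u,u)=0$. It vanishes outside $\Omega$ by Rellich's lemma and analyticity. It then has zero Cauchy data on $\partial\Omega$, so it also vanishes in $\Omega$.

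For the slab, the problem is an ordinary differential equation with real coefficients and impedance conditions. Taking the imaginary part of the form shows that a homogeneous solution vanishes at the endpoints, and hence identically. The bound is uniform for bounded $\xi$ by continuity. For large $\xi$ it follows because the real part of the form is definite.

The adjoint statements follow by complex conjugation. ∎

### 5.3 The two-scale expansion

**Lemma 5.3.** *There is a linear map $\mathcal J$ such that, whenever $\|u\|_*\le1$,*
$$\|\mathcal Ju\|_1\le C,\qquad\|\mathcal Ju-u\|\le C\varepsilon,\qquad\|\nabla\mathcal Ju\|_\Sigma\le C\sqrt\varepsilon, \tag{5.5}$$
$$|\mathfrak b_\varepsilon(\mathcal Ju,w)-\mathfrak b_0(u,w)|\le C\big(\varepsilon\|w\|_1+\sqrt\varepsilon\,\|\nabla w\|_\Sigma\big)\qquad(w\in H^1(U)). \tag{5.6}$$
*Moreover, $\mathcal Ju=u$ outside $\Omega$ and near $\partial\Omega$. There is a map $\mathcal J'$ with the same properties for the adjoint forms.*

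*Proof.* Since $\ell_j(1)=0$, we can write $\ell_{j,n}(v)=\int\sigma_{j,n}\cdot\nabla v$. Here $\sigma_{j,n}=\sigma_j(\cdot-n)$ is a real $L^2$ field supported in the inclusion. Define
$$\mathsf KX=\mathbf 1_FX-\mu^{-1}\sum_{j,n}\sigma_{j,n}\int\sigma_{j,n}\cdot X,$$
and let $\mathsf K_\varepsilon$ be its rescaled version for the retained inclusions. This operator is uniformly bounded on $L^2$ and acts over distances at most $\sqrt d\,\varepsilon$. We have
$$\mathfrak q_\varepsilon(v,w)=\int_U\mathsf K_\varepsilon\nabla v\cdot\nabla\bar w. \tag{5.7}$$

Extend $\psi_j$ harmonically into the inclusions, and put $\chi_j=\psi_j-y_j$. By (4.4), the periodic field $J_j=\mathsf K\nabla\psi_j$ is divergence free and has mean $ae_j$. Hence $J_j-ae_j=\operatorname{div}S_j$ for a periodic skew-symmetric matrix $S_j\in H^1_{\rm loc}$.

Let $G$ be the mollification of $\nabla u$ at scale $\varepsilon$, multiplied by a cutoff with gradient $O(\varepsilon^{-1})$. The cutoff is supported in $\Omega$ at depth at least $4d\varepsilon$, and equals one at depth greater than $5d\varepsilon$. Define
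$$\mathcal Ju=u+\varepsilon\sum_j\chi_j(x/\varepsilon)\,G_j.$$
For a cell $\square$ of side $\varepsilon$, let $\square^*$ be its $\varepsilon$-neighbourhood. Then
$$\varepsilon^{d/2}\sup_\square(|G|+\varepsilon|\nabla G|)\le C\|\nabla u\|_{\square^*}.$$
On cells where the cutoff equals one, we also have
$$\|G-\nabla u\|_\square+\varepsilon^{1+d/2}\sup_\square|\nabla G|\le C\varepsilon\|\nabla^2u\|_{\square^*}.$$
These bounds control products of $G$ and $\nabla G$ with rescaled periodic $L^2$ functions. Together with (5.1) for $\nabla u$, they give (5.5).

Next,
$$\nabla\mathcal Ju=\sum_j(\nabla\psi_j)(x/\varepsilon)\,G_j+(\nabla u-G)+\varepsilon\sum_j\chi_j(x/\varepsilon)\nabla G_j.$$
Commuting $\mathsf K_\varepsilon$ with $G_j$ costs a local factor $C\varepsilon\sup|\nabla G|$. It follows that
$$\mathsf K_\varepsilon\nabla\mathcal Ju-\hat a\nabla u=\sum_j(\operatorname{div}S_j)(x/\varepsilon)\,G_j+X,\qquad\|X\|_{U\setminus\Sigma}\le C\varepsilon,\quad\|X\|_\Sigma\le C\sqrt\varepsilon.$$
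Pair this identity with $\nabla w$ and integrate by parts. By skew-symmetry, the sum may be replaced by $-\varepsilon\sum_jS_j(x/\varepsilon)\nabla G_j$, which obeys the same bounds as $X$. Now (5.6) follows from (5.2) and (5.5). For $\mathcal J'$, use $\bar\chi_j$. ∎

### 5.4 From stability to an error estimate

**Definition 5.4.** The problem is *stable* if, for every $v=Ev$, there is $w\in H^1(U)$ with $\|w\|_1\le C\|v\|_1$ and
$$\|\nabla v\|^2_{F_\varepsilon}\le C|\mathfrak b_\varepsilon(v,w)|+C\big(\|v\|+\varepsilon\|v\|_1\big)\|v\|_1. \tag{5.8}$$

A *unit datum* is a functional of one of two types. For a body, it is $\mathcal F(w)=\int f\bar w$ with $f\in L^2(F_\varepsilon\cap U)$ and $\|f\|\le1$. For the slab, it is $\mathcal F(w)=g\cdot\bar{\mathbf w}$ with $|g|\le1$.

**Proposition 5.5.** *Suppose that the problem is stable, and let $\mathcal F,\mathcal G$ be unit data. Then $\mathfrak b_\varepsilon(u_\varepsilon,\cdot)=\mathcal F$ has a unique solution $u_\varepsilon\in\operatorname{ran}E$, and*
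$$\|u_\varepsilon\|_1\le C,\qquad|\mathcal G(u_\varepsilon-u_0)|\le C\varepsilon.$$

*Proof.* Let $v=Ev$, and let $B$ be the norm of the functional $\mathfrak b_\varepsilon(v,\cdot)$ on $H^1(U)$. By (5.4) and (5.8),
$$\|v\|_1\le C(B+\|v\|).$$
Put $v_0=v$ for a body. For the slab, let $v_0$ be the component of $v$ of order zero, so that $\|v-v_0\|\le\varepsilon\|v\|_1$. Solve $\mathfrak b_0(\cdot,w_0)=(\cdot,v_0)_{L^2}$ by Lemma 5.2. Lemma 5.3 gives
$$\|v_0\|^2=\mathfrak b_0(v,w_0)\le|\mathfrak b_\varepsilon(v,\mathcal J'w_0)|+C\sqrt\varepsilon\|v\|_1\|v_0\|\le C\big(B+\sqrt\varepsilon\|v\|_1\big)\|v_0\|.$$
Hence $\|v\|_1\le CB$. For fixed $\varepsilon$, the form $\mathfrak b_\varepsilon$ is coercive up to a compact perturbation on $\operatorname{ran}E$, because $M_D$ differs by a compact form from its non-negative value at $z=0$. So the problem and its adjoint have uniformly bounded inverses.

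Put $e=u_\varepsilon-\mathcal Ju_0$. Then $\mathfrak b_\varepsilon(e,w)=\mathfrak b_0(u_0,w)-\mathfrak b_\varepsilon(\mathcal Ju_0,w)$ is bounded by the right side of (5.6), and so $\|Ee\|_1\le C\sqrt\varepsilon$.

Now let $w_\varepsilon,w_0$ solve the two adjoint problems with datum $\mathcal G$. In the same way, $e'=E(w_\varepsilon-\mathcal J'w_0)$ satisfies $\|e'\|_1\le C\sqrt\varepsilon$. On $F_\varepsilon$ we have $w_\varepsilon=\mathcal J'w_0+e'$. By (5.5) and (5.6),
$$|\mathcal G(e)|=|\mathfrak b_\varepsilon(e,\mathcal J'w_0+e')|\le C\varepsilon+C\sqrt\varepsilon\,\big(\|\nabla\mathcal J'w_0\|_\Sigma+\|e'\|_1\big)\le C\varepsilon.$$
Finally, $|\mathcal G(\mathcal Ju_0-u_0)|\le C\varepsilon$ by Lemma 5.3. ∎

## 6. Stability

### 6.1 Non-real frequencies

**Proposition 6.1.** *For a body made of either model, the problem is stable if $\operatorname{Im}\mu<0$.*

*Proof.* Take $w=v$, and put $X=\mathfrak q_\varepsilon(v,v)+\mathfrak d_\lambda(v,v)$. By (2.2),
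$$\varepsilon^{d-2}\sum|\ell_{j,n}(v^\varepsilon)|^2\le C|\operatorname{Im}X|.$$
Taking the real part of $X$ then gives $\|\nabla v\|_{F_\varepsilon}^2\le C|X|$. Now apply (5.2). ∎

### 6.2 The slab at real frequencies

**Proposition 6.2.** *The slab problem is stable for every $\mu\in(\mu_T,\mu_L)$.*

*Proof.* **Step 1: one cell.** Let $\mathcal W$ consist of the functions in $H^1(F\cap Q)$ that are periodic in $y'$, with no condition at $y_d=\pm\frac12$. Define $\mathfrak q$ on $\mathcal W$ by (4.2).

For $j<d$, the functional $\ell_j$ depends only on the part of $v$ that is even in $y_d$. This part is periodic in all variables, and its energy is at most that of $v$. Hence $\sum_{j<d}|\ell_j(v)|^2\le\mu_T(v,v)_F$, and
$$\mathfrak q(v,v)\ge(1-\mu_T/\mu)(v,v)_F\qquad\text{if }\ell_d(v)=0. \tag{6.1}$$

Let $\psi=\psi_d+\frac12$. Since $\chi_d$ is odd and periodic in $y_d$, the function $\psi$ equals $0$ on the bottom face of $Q$ and $1$ on the top face. By (4.4), $\mathfrak q(\psi,\psi)=a<0$. The field $J_d$ is divergence free and equals $\nabla\psi$ near $\partial Q$. Green's formula therefore gives
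$$\mathfrak q(v,\psi)=a\,(V^+-V^-),\qquad V^\pm=\frac1a\int_{y_d=\pm1/2}v\,\partial_d\psi\,dy'. \tag{6.2}$$
The weight $a^{-1}\partial_d\psi$ is the same on both faces. Taking $v=\psi$ shows that it has integral one.

Suppose that $V^+=V^-$. By (6.1), $\ell_d(\psi)\ne0$, so we can write $v=v_1+t\psi$ with $\ell_d(v_1)=0$. Since $\mathfrak q(v,\psi)=0$, we have $\mathfrak q(v_1,v_1)=\mathfrak q(v,v)+a|t|^2$. Thus
$$\mathfrak q(v,v)=\mathfrak q(v_1,v_1)+|a||t|^2\ge c\,(v,v)_F\qquad\text{if }V^+=V^-. \tag{6.3}$$

**Step 2: periodic functions on the slab.** Let $\xi=0$. Let $V_m$ be the weighted mean (6.2) of $v$ over the plane $x_d=m\varepsilon$. Between this plane and the next, define in cell coordinates
$$Pv=V_m+(V_{m+1}-V_m)\psi,\qquad Tv=v-2Pv.$$
The function $Pv$ equals the constant $V_m$ on the $m$-th plane, so it belongs to $H^1(U)$. By (6.2) and the trace inequality in each cell,
$$\|Tv\|_1\le C\|v\|_1,\qquad\|Tv\|\le C(\|v\|+\varepsilon\|v\|_1). \tag{6.4}$$
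All weighted means of $v-Pv$ vanish. Hence $v-Pv$ is $\mathfrak q_\varepsilon$-orthogonal to $Pv$. By (6.3) and $a<0$,
$$\mathfrak q_\varepsilon(v,Tv)=\mathfrak q_\varepsilon(v-Pv,v-Pv)-\mathfrak q_\varepsilon(Pv,Pv)\ge c\|\nabla v\|_{F_\varepsilon}^2. \tag{6.5}$$

**Step 3: general $\xi$.** Write $v=e^{i\xi\cdot x'}\tilde v$ and take $w=e^{i\xi\cdot x'}T\tilde v$. Conjugation by $e^{i\xi\cdot x'}$ changes $\mathsf K_\varepsilon$ by $O(\varepsilon|\xi|)$ and $\nabla$ by a term of order zero. By (5.7) and (6.4),
$$|\mathfrak q_\varepsilon(v,w)-\mathfrak q_\varepsilon(\tilde v,T\tilde v)|\le C(\|v\|+\varepsilon\|v\|_1)\|v\|_1.$$
On the faces of the slab, $v$ and $w$ have the same non-zero orders. These orders therefore contribute a non-negative amount to $\mathfrak d_z(v,w)$. The term $\mathbf v\cdot\bar{\mathbf w}$ is bounded by the right side above, by (6.4) and the inequality $|\mathbf v|^2\le C\|v\|\|v\|_1$. Now (5.8) follows from (5.2) and (6.5). ∎

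### 6.3 An arbitrary body at real frequencies

**Proposition 6.3.** *Consider Model P with $b$ sufficiently small, depending only on $d$. There is a non-empty open interval $I\subset(\mu_T,\mu_L)$, independent of $r$ and $\Omega$, such that the problem for a body is stable for every $\mu\in I$.*

*Proof.* In this proof $C_0$ denotes constants that depend only on $d$.

**Step 1: a plate measures a difference between two cubes.** Identify the plate $D_j+n$ with the lattice edge $e=(n,n+e_j)$. For a function $V$ on $\mathbb Z^d$, write $\partial_eV=V_{n+e_j}-V_n$. Let $\Phi>0$ be the absolute value of the flux of $\phi_j$ through one large face of its plate, and put $l_e=-\ell_{j,n}/\Phi$. Let $V_n(v)$ be the mean of $v$ over the shell $\frac18<|y-n|<\frac14$. We claim that
$$|l_e(v)-\partial_eV(v)|\le C_0\|\nabla v\|_{L^2(F\cap((Q+n)\cup(Q+n+e_j)))}. \tag{6.6}$$

The two large faces contribute to $l_e(v)$ the difference of two weighted means of $v$, with uniformly bounded weights. These faces lie on the boundaries of the cubes of half-side $\frac12-b$ centred at $n$ and $n+e_j$. Each such cube lies in $F$, apart from a ball of radius $r=O(b)$ at its centre. Extend $v$ into this ball, with a scale-invariant bound on the gradient. The trace and Poincaré inequalities then compare the two face means with $V_n$ and $V_{n+e_j}$.

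On a narrow face $|y_i-n_i|=\frac12-2b$, the weight is $O(b)$ and is odd across the thickness of the plate. Apply the same inequalities on the adjacent rectangles
$$|y_j-n_j-\tfrac12|<b,\qquad\tfrac12-2b<|y_i-n_i|<\tfrac12-b,$$
which lie in $F$, and integrate in the remaining variables. This bounds the contribution of the narrow faces and proves (6.6).

We now return to the sample, and apply $l_e$ and $V_n$ to $v^\varepsilon$ without changing notation. The retained edges are those with at least one endpoint in $Z$. For a function $X$ on these edges, put $|X|^2=\varepsilon^{d-2}\sum_e|X_e|^2$. With $\alpha=\Phi^2/\mu$, we have
$$\mathfrak q_\varepsilon(v,v)=\|\nabla v\|^2_{F_\varepsilon}-\alpha|l(v)|^2,\qquad|l(v)-\partial V(v)|\le C_0\|\nabla v\|_{F_\varepsilon}. \tag{6.7}$$

**Step 2: differences between cubes cost little energy.** The $(d-2)$-dimensional faces of the cells have zero capacity. A logarithmic cutoff gives a periodic Lipschitz function $\zeta$ that equals $1$ within distance $2b$ of these faces and $0$ beyond distance $\frac18$, with
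$$\omega:=\|\zeta\|_{H^1(Q)}\to0\qquad(b\to0).$$
Let $W$ be a lattice function supported in $Z$, and let $\widetilde W$ be its continuous multilinear interpolant. On the landscape in the $n$-th cell, set
$$\mathcal IW=W_n+\zeta\,(\widetilde W-W_n).$$
These pieces match. On a cell face carrying a plate, $\zeta=1$ off the plate. On a face without a plate, $W$ vanishes in both adjacent cells. Extend $\mathcal IW$ harmonically into the inclusions.

The function $\widetilde W-W_n$ and its gradient are bounded by nearby differences of $W$. Also $V(\mathcal IW)=W$. Hence (6.7) gives
$$\|\nabla\mathcal IW\|_{F_\varepsilon}\le C_0\omega|\partial W|,\qquad|l(\mathcal IW)-\partial W|\le C_0\omega|\partial W|. \tag{6.8}$$

We can now locate $\mu_T$ and $\mu_L$ by (4.3). Apply (6.6) to periodic functions, for which $\partial V=0$. Then apply the construction of $\mathcal IW$ to $W_n=n_j$ in the infinite lattice. For small $b$ this yields
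$$\mu_T\le C_0\Phi^2,\qquad\mu_L\ge\frac{\Phi^2}{C_0\omega^2}. \tag{6.9}$$

**Step 3: the boundary.** Let $v=Ev$. Let $\Omega'$ be the $2d\varepsilon$-neighbourhood of $\Omega$, which contains all retained inclusions. Extend $v|_{U\setminus\Omega'}$ to $\tilde v\in H^1(U)$ by reflecting along the normals to $\partial\Omega'$ and cutting off in a thin collar of fixed width. The reflection is nearly an isometry in this collar, so
$$\|\nabla\tilde v\|\le C_0\|\nabla v\|_{F_\varepsilon}+C_\Omega\|v\|.$$
Put $Y=V(v-\tilde v)$ and $W=\mathbf 1_ZY$. On retained edges,
$$\partial V(v)-\partial W=\partial V(\tilde v)+\partial(\mathbf 1_{Z^c}Y).$$
The first term on the right has norm at most $C_0\|\nabla\tilde v\|$. The second involves only the values $Y_n$ at points $n\notin Z$ adjacent to $Z$.

From such a point, move in the coordinate direction closest to the outward normal of $\Omega$. For small $\varepsilon$, each step increases the distance from $\Omega$ by at least $\varepsilon/(2\sqrt d)$. The path therefore stays outside $Z$. Within $C_0$ steps it reaches a cell outside $\Omega'$, where $Y=0$.

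There is no plate between consecutive cells of this path. So each increment of $Y$ is controlled by the energies of $v$ and $\tilde v$ in a box of fixed shape contained in $F_\varepsilon$. The paths have bounded overlap. Combining this with (6.7), we obtain
$$|l(v)-\partial W|\le C_0\|\nabla v\|_{F_\varepsilon}+C_\Omega\|v\|. \tag{6.10}$$

**Step 4: the test function.** Take $w=v-2\mathcal IW$. It equals $v$ near $\partial U$. For fixed $b$, the bounds (5.4), (6.8) and (6.10), with Poincaré's inequality in $U$, give $\|w\|_1\le C\|v\|_1$.

Fix one constant $C_0\geq1$ in (6.8)–(6.10), and suppose that $C_0\omega\le\frac18$. Write $\mathsf e=\|\nabla v\|_{F_\varepsilon}$ and $\mathsf w=|\partial W|$. Then
$$\begin{aligned}\operatorname{Re}\mathfrak q_\varepsilon(v,w)&\ge\mathsf e^2-2C_0\omega\,\mathsf e\mathsf w+\alpha\big(|l(\mathcal IW)|^2-|l(v)-l(\mathcal IW)|^2\big)\\&\ge\big(\tfrac34-4C_0^2\alpha\big)\mathsf e^2+\big(\tfrac12\alpha-4C_0^2\omega^2\big)\mathsf w^2-C\|v\|^2.\end{aligned}$$
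Let $I$ be the set of $\mu$ for which
$$8C_0^2\omega^2<\alpha<\frac1{16C_0^2}.$$
It is non-empty for small $b$, and lies in $(\mu_T,\mu_L)$ by (6.9). For $\mu\in I$ we have $\operatorname{Re}\mathfrak q_\varepsilon(v,w)\ge\frac12\mathsf e^2-C\|v\|^2$. Since $\mathfrak d_\lambda(v,w)=\mathfrak d_\lambda(v,v)$, inequality (5.8) follows from (2.2) and (5.2). ∎

## 7. Homogenization result

For a body, let $R_\varepsilon(z)$ be the outgoing resolvent of $A_\varepsilon$. Let $R_{\rm hom}(\mu)$ be the outgoing solution operator, given by Lemma 5.2, of
$$-\operatorname{div}(\hat a\nabla u)-\lambda\hat\rho\,u=f\quad\text{in }\mathbb R^d.$$

**Theorem 7.1.** *Let $d\ge2$. Let $\Omega$ be a bounded smooth domain with connected exterior, and let $U\supset\overline\Omega$ be a ball. In each of the following cases, for all small $\varepsilon$,*
$$\big\|\mathbf 1_{F_\varepsilon\cap U}\big(R_\varepsilon(\lambda-\varepsilon^2\mu)-R_{\rm hom}(\mu)\big)\mathbf 1_{F_\varepsilon\cap U}\big\|_{L^2\to L^2}\le C\varepsilon.$$

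*(a) The cell is that of Model P with $b$ small, $\mu\in I$ is real, and $a(\mu)\ne-1$. Here $a(\mu)<0$, and $\rho$ can be given any negative value outside a finite set. Neither the cell nor $I$ depends on $\Omega$ or $\varepsilon$.*

*(b) The cell is that of either model, and $\operatorname{Im}\mu<0$. Model B realizes in this way every pair $(a,\rho)$ with $\operatorname{Im}a<0$ and $\rho\in\mathbb R\setminus\{1\}$.*

*Proof.* Stability holds by Proposition 6.3 or 6.1. Apply Proposition 5.5 and take the supremum over $\mathcal F$ and $\mathcal G$. The claims about $\rho$ are Lemma 4.1. In case (a), $a(\mu)<0$ because $I\subset(\mu_T,\mu_L)$. In case (b), Lemma 4.2 shows that $\mu\mapsto a(\mu)$ maps the lower half-plane onto itself. ∎

**Remark.** A plane wave $e^{ik\cdot x}$ solves the homogeneous equation (1.2) when
$$z=\lambda-\varepsilon^2\Big(\mu_T+\frac{p^2|k|^2}{a_0|k|^2-\lambda\rho}\Big).$$
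For $\rho<0$, this is a decreasing function of $|k|$. The group and phase velocities of the homogenized medium therefore point in opposite directions.

## 8. A closer look at the slab: the perfect lens

By Lemma 4.1, we can fix a cell of Model B with $\rho=-1$. Put
$$\mu_*=\mu_T+\frac{p^2}{1+a_0}\in(\mu_T,\mu_L),\qquad z=\lambda-\varepsilon^2\mu_*,$$
so that $a(\mu_*)=-1$. Let $\gamma=(z-|\xi|^2)^{1/2}$, chosen positive or positive imaginary, and let $\kappa=\operatorname{Im}\gamma$.

The *scattering problem* asks for a quasiperiodic solution of $A_\varepsilon u=zu$ in $\mathbb R^d$ whose non-zero orders decay away from the slab, and for which
$$\hat u_0=e^{i\gamma x_d}+\mathsf R_\varepsilon e^{-i\gamma x_d}\quad(x_d<0),\qquad\hat u_0=\mathsf T_\varepsilon e^{i\gamma(x_d-L)}\quad(x_d>L).$$
Without inclusions, the transmission coefficient would be $e^{i\gamma L}$. For Pendry's lens it is $e^{-i\gamma L}$, so an evanescent wave is multiplied by $e^{\kappa L}$.

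**Theorem 8.1 (Perfect lens).** *There are $c,C,N>0$, independent of $\varepsilon$ and $\xi$, with the following property. Suppose that $|\xi|\le L^{-1}\log(1/\varepsilon)$, $\gamma\neq0$, and*
$$\delta:=\varepsilon\langle\xi\rangle^N\big(1+|\gamma|^{-1}\big)e^{\kappa L}\le c.$$
*Then the scattering problem has a unique solution, and*
$$|\mathsf T_\varepsilon e^{i\gamma L}-1|\le C\delta,\qquad|\mathsf R_\varepsilon|\le C\delta\,e^{\kappa L}.$$

*Proof.* Let $\mathsf G_\varepsilon$ and $\mathsf G_0$ be the $2\times2$ matrices taking $g$ to $\mathbf u$ in the auxiliary slab problems of Section 5. By Propositions 5.5 and 6.2, there is $N_0$ such that
$$|\mathsf G_\varepsilon-\mathsf G_0|\le C\varepsilon\langle\xi\rangle^{N_0}. \tag{8.1}$$

The auxiliary boundary condition is $\partial_\nu\mathbf u-i\mathbf u=g$. The scattering problem requires $\partial_\nu\mathbf u-i\gamma\mathbf u=h$, where $h=(-2i\gamma,0)$. It is therefore equivalent to
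$$(\mathrm{Id}-\beta\mathsf G_\varepsilon)\mathbf u=\mathsf G_\varepsilon h,\qquad\beta=i(\gamma-1),\qquad\mathbf u=(1+\mathsf R_\varepsilon,\mathsf T_\varepsilon). \tag{8.2}$$

In the homogenized slab, the equation is $W''+\gamma^2W=0$ and the conormal derivative is $-\partial_\nu W$. The function $W=e^{-i\gamma x_d}$ satisfies the scattering boundary conditions with data $(-2i\gamma,0)$. By reflection, general data are taken to boundary values by the matrix
$$\mathsf N=\frac i{2\gamma}\begin{pmatrix}1&e^{-i\gamma L}\\e^{-i\gamma L}&1\end{pmatrix}.$$
As in (8.2), $(\mathrm{Id}-\beta\mathsf G_0)\mathsf N=\mathsf G_0$. Hence
$$(\mathrm{Id}-\beta\mathsf G_0)^{-1}=\mathrm{Id}+\beta\mathsf N,\qquad|\mathrm{Id}+\beta\mathsf N|\le C(1+|\gamma|^{-1})e^{\kappa L}.$$
Take $N=N_0+1$. By (8.1) and a Neumann series, $\mathrm{Id}-\beta\mathsf G_\varepsilon$ is invertible when $\delta\le c$, with a bound of the same form.

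Finally, put $\mathbf u^0=\mathsf Nh=(1,e^{-i\gamma L})$. Then
$$(\mathrm{Id}-\beta\mathsf G_\varepsilon)(\mathbf u-\mathbf u^0)=(\mathsf G_\varepsilon-\mathsf G_0)(h+\beta\mathbf u^0).$$
Thus $|\mathbf u-\mathbf u^0|\le C\delta e^{\kappa L}$, which gives both estimates. ∎

Now fix $0<t<L$. An *object* $\varphi\in L^2(\mathbb R^{d-1})$ on the plane $x_d=-t$ emits the incident field
$$(2\pi)^{-(d-1)/2}\int\hat\varphi(\xi)\,e^{i\xi\cdot x'+i\gamma(x_d+t)}\,d\xi.$$
Let $u_\varepsilon$ be the corresponding superposition of solutions of the scattering problem.

**Corollary 8.2 (Imaging).** *Let $0<\eta<1$. Suppose that $\hat\varphi$ is supported in*
$$\mathcal B_\varepsilon=\big\{\xi:\ |\xi|\le(1-\eta)L^{-1}\log(1/\varepsilon),\ \ \big||\xi|^2-z\big|\ge\varepsilon\big\}.$$
*Then, for small $\varepsilon$ and with $C$ independent of $\varphi$,*
$$\|u_\varepsilon(\cdot,2L-t)-\varphi\|_{L^2(\mathbb R^{d-1})}\le C\varepsilon^{\eta/2}\|\varphi\|_{L^2(\mathbb R^{d-1})}.$$

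*Proof.* Let $\xi\in\mathcal B_\varepsilon$. If $|\gamma|\le1$, then $\delta\le C\sqrt\varepsilon$. Otherwise $\kappa\le|\xi|$ gives $\delta\le C\varepsilon^\eta\log^N(1/\varepsilon)$. In both cases $\delta\le C\varepsilon^{\eta/2}$.

On the plane $x_d=2L-t$, the component of order zero has amplitude
$$\hat\varphi\,e^{i\gamma t}\,\mathsf T_\varepsilon\,e^{i\gamma(L-t)}=\hat\varphi\,(1+O(\delta)).$$
By Proposition 5.5, the non-zero orders at $x_d=L$ have $\ell^2$ norm at most $|\hat\varphi|$ times a power of $1/\varepsilon$. They are damped by a factor at most $e^{-\pi(L-t)/\varepsilon}$ before reaching the image plane. The sets $\mathcal B_\varepsilon+2\pi k/\varepsilon$ are disjoint, so Plancherel's theorem completes the proof. ∎

**Remark.** A conventional lens transmits only the propagating wavenumbers $|\xi|<\sqrt z$. Here the frequency tends to $\sqrt\lambda$, and the distance $2L$ from object to image is fixed. Yet every $\xi$ with $|\xi|^2\ne\lambda$ eventually belongs to $\mathcal B_\varepsilon$, so the resolution is unlimited as $\varepsilon\to0$. The price is that the frequency must be tuned within a window of width $O(\varepsilon^2)$. The logarithmic bandwidth has the order predicted in [16, 21]; we do not prove that it is optimal for this composite.

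## References

[1] H. Ammari, B. Fitzpatrick, H. Lee, S. Yu, H. Zhang. Double-negative acoustic metamaterials. *Quart. Appl. Math.* 77 (2019).

[2] E. Bonhomme, M. Duerinckx, A. Gloria. Homogenization of the stochastic double-porosity model. arXiv:2502.02847.

[3] A.-S. Bonnet-Ben Dhia, L. Chesnel, P. Ciarlet Jr. T-coercivity for scalar interface problems between dielectrics and metamaterials. *ESAIM Math. Model. Numer. Anal.* 46 (2012).

[4] É. Bonnetier, C. Dapogny, F. Triki. Homogenization of the eigenvalues of the Neumann–Poincaré operator. *Arch. Ration. Mech. Anal.* 234 (2019).

[5] G. Bouchitté, D. Felbacq. Homogenization near resonances and artificial magnetism from dielectrics. *C. R. Math.* 339 (2004).

[6] R. Bunoiu, K. Ramdani. Homogenization of materials with sign changing coefficients. *Commun. Math. Sci.* 14 (2016).

[7] Y. Chen, R. Lipton. Resonance and double negative behavior in metamaterials. *Arch. Ration. Mech. Anal.* 209 (2013).

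[8] K. D. Cherednichenko, S. Cooper. Resolvent estimates for high-contrast elliptic problems with periodic coefficients. *Arch. Ration. Mech. Anal.* 219 (2016).

[9] K. D. Cherednichenko, Y. Y. Ershova, A. V. Kiselev. Effective behaviour of critical-contrast PDEs: micro-resonances, frequency conversion, and time dispersive properties. I. *Comm. Math. Phys.* 375 (2020).

[10] S. Cooper, I. Kamotski. Quantitative high-contrast homogenisation of composite media with highly anisotropic fibres. arXiv:2611.18354.

[11] M. Costabel, E. Stephan. A direct boundary integral equation method for transmission problems. *J. Math. Anal. Appl.* 106 (1985).

[12] Y. Ding, Z. Liu, C. Qiu, J. Shi. Metamaterial with simultaneously negative bulk modulus and mass density. *Phys. Rev. Lett.* 99 (2007).

[13] A. Lamacz, B. Schweizer. A negative index meta-material for Maxwell's equations. *SIAM J. Math. Anal.* 48 (2016).

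[14] J. Li, C. T. Chan. Double-negative acoustic metamaterial. *Phys. Rev. E* 70 (2004).

[15] Y.-S. Lim. A high-contrast composite with annular inclusions: norm-resolvent asymptotics. arXiv:2212.10206.

[16] R. Merlin. Analytical solution of the almost-perfect-lens problem. *Appl. Phys. Lett.* 84 (2004).

[17] J.-C. Nédélec. *Acoustic and Electromagnetic Equations.* Springer, 2001.

[18] H.-M. Nguyen. Superlensing using complementary media. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 32 (2015).

[19] J. B. Pendry. Negative refraction makes a perfect lens. *Phys. Rev. Lett.* 85 (2000).

[20] A. H. Schatz. An observation concerning Ritz–Galerkin methods with indefinite bilinear forms. *Math. Comp.* 28 (1974).

[21] D. R. Smith, D. Schurig, M. Rosenbluth, S. Schultz, S. A. Ramakrishna, J. B. Pendry. Limitations on subdiffraction imaging with a negative refractive index slab. *Appl. Phys. Lett.* 82 (2003).

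[22] T. A. Suslina. Homogenization of the Dirichlet problem for elliptic systems: $L^2$-operator error estimates. *Mathematika* 59 (2013).

[23] V. G. Veselago. The electrodynamics of substances with simultaneously negative values of $\epsilon$ and $\mu$. *Sov. Phys. Usp.* 10 (1968).

[24] V. V. Zhikov. On an extension of the method of two-scale convergence and its applications. *Sb. Math.* 191 (2000).

[25] V. V. Zhikov, S. E. Pastukhova. Operator estimates in homogenization theory. *Russian Math. Surveys* 71 (2016).
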